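\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\act}{\curvearrowright}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title[The second cohomology of Bernoulli shifts]{The second $\mathbb{T}$-valued cohomology group of Bernoulli shifts of $SL_3(\mathbb{Z})$}
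\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H^2(\Gamma\act X;\T)=H^2(\Gamma,\T)$ for every Bernoulli shift of every lattice $\Gamma$ in $SL_3(\R)$. For $\Gamma=SL_3(\Z)$ this group is $(\Z/2\Z)^2$, and the corresponding equality fails in degree three. This answers a question of Yongle Jiang and, for these lattices, the degree two case of a question of Sorin Popa. The degree equals the rank, and the relevant differential has no spectral gap. In its place we use a martingale inequality for sparse factors of Bernoulli shifts.
\end{abstract}

\maketitle

\section{Introduction}

Let a countably infinite group $\Gamma$ act on a standard probability space $X$ preserving the measure, and let $\T=\R/\Z$. The \textbf{$n$th cohomology group} of the action is $H^n(\Gamma\act X;\T)=H^n(\Gamma,L^0(X,\T))$, where $L^0$ stands for measurable maps modulo null sets. For a free action it depends only on the orbit equivalence relation. By the work of Feldman and Moore \cite{FM}, the second group parametrizes the Cartan inclusions which realize this relation. The constant functions give a natural map
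\begin{equation}\label{nat}
H^n(\Gamma,\T)\longrightarrow H^n(\Gamma\act X;\T).
\end{equation}
A basic problem is to decide when it is an isomorphism for a \textbf{Bernoulli shift} $X=(X_0,\mu_0)^\Gamma$. Popa asked whether this is so for $n>1$ when $\Gamma$ has property (T) \cite[Section 6.6]{Popa}. The closest earlier results are the following.

\begin{itemize}
\item \cite{PS} If $\Gamma$ has property (T), then \eqref{nat} is an isomorphism for $n=1$ and every base. Popa's cocycle superrigidity theorem \cite{Popa} extends this to many non-abelian targets.
\item \cite{Jiang} For some property (T) groups of cohomological dimension two, \eqref{nat} is not onto for $n=2$. The obstruction is $H^2(\Gamma,\Z\Gamma)$.
\item \cite{BS,BBBS} Lattices of higher rank satisfy vanishing theorems in degrees below the rank, for unitary and certain Banach coefficients.
\end{itemize}

Jiang \cite[Remark 4.5]{Jiang} left open the computation of the second group for property (T) groups, and singled out the case of $SL_3(\Z)$. We prove the following theorem.

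\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $SL_3(\R)$, let $(X_0,\mu_0)$ be any standard probability space, and let $X=X_0^\Gamma$. Then the natural map
$$H^2(\Gamma,\T)\longrightarrow H^2(\Gamma\act X;\T)$$
is an isomorphism. In particular, $H^2(SL_3(\Z)\act X;\T)\cong(\Z/2\Z)^2$.
\end{theorem}

\begin{remark}
(a) Injectivity is known \cite[Lemma 2.9]{Jiang}. The new assertion is that every measurable $2$-cocycle untwists.

(b) The group $SL_3(\R)$ has a tempered representation with non-zero cohomology in degrees $2$ and $3$ \cite{BW}. Hence its symmetric space carries almost closed $L^2$-forms of degree two which are far from the exact ones. So the spectral gap that drives the proof in degree one is missing here.
\end{remark}

As in Popa's work, we compare a cocycle $c(Y)$ with $c(Y')$, where $Y'$ is a slight resampling of $Y\in X$. Lift the difference to a real cochain $x$. Then $dx$ is a sparse integral cocycle, and we choose the lift so that the size $\delta$ of $dx$ is nearly minimal. We show that a real primitive of such a cocycle has squared norm at least of order $1/\log(1/\delta)$. Unless $\delta=0$, letting the noise tend to zero produces a bounded martingale whose $n$th increment has squared norm at least of order $1/n$. This is impossible.

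Several ingredients adapt known ideas. Lemma \ref{labels} is a weighted version of Fr\k{a}czyk's entropy support maps \cite{Fr}, written in terms of F\"ollmer's drift \cite{Fo}. The flows in Proposition \ref{fill} come from the work of Pansu \cite{Pa} and of Bourdon and R\'emy \cite{BR} on $L^p$-cohomology. Lemma \ref{kernel} uses Rumin's correction of horizontal forms \cite{Ru}, and Lemma \ref{bilinear} is modelled on the dyadic Carleson embedding theorem.

In Section \ref{sec2} we set up random cochains on the symmetric space and prove four lemmas. Section \ref{sec3} contains the proof of Theorem \ref{main}. We give applications in Section \ref{sec4} and list some questions in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

We begin with a descent lemma, which extends \cite[Lemma 2.9]{Jiang} in the Bernoulli case.

\begin{lemma}\label{descent}
Let $\Gamma$ be an infinite property (T) group, and let $\Omega_0\to X_0$ be a measure preserving map, where $X_0$ may be a point. Put $\Omega=\Omega_0^\Gamma$ and $X=X_0^\Gamma$. Then pull-back identifies $H^2(\Gamma\act X;\T)$ with the group of classes in $H^2(\Gamma\act\Omega;\T)$ whose two pull-backs to $\Omega\times_X\Omega$ agree.
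\end{lemma}

\begin{proof}
The fibre powers $\Omega^{[k]}$ over $X$ are Bernoulli shifts. The sequence
$$0\to L^0(X,\T)\to L^0(\Omega^{[1]},\T)\to L^0(\Omega^{[2]},\T)\to\cdots$$
is exact, as one sees by freezing one variable along a generic measurable section. So there is a spectral sequence with $E_1^{k,q}=H^q(\Gamma\act\Omega^{[k+1]};\T)$ converging to $H^{k+q}(\Gamma\act X;\T)$. By ergodicity and \cite{PS}, the rows $q=0,1$ consist of copies of $H^q(\Gamma,\T)$, with differentials alternately zero and the identity. Thus $E_2^{k,q}=0$ for $k>0$ and $q\le1$, and $H^2(\Gamma\act X;\T)=E_2^{0,2}$.
\end{proof}

Next we describe the geometry. Let $G=SL_3(\R)$ and $S=G/SO(3)$, with base point $o$. It suffices to prove Theorem \ref{main} for a normal subgroup of finite index. Indeed, the restricted action is Bernoulli, so \eqref{nat} is then an isomorphism for the subgroup in degrees $\le2$, and one compares Hochschild--Serre spectral sequences. By arithmeticity \cite{Ma} and reduction theory \cite{BoS}, we may therefore assume that $\Gamma$ is torsion free and that one of the following holds.

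\begin{itemize}
\item[(A)] $\Gamma$ has finite index in $SL_3(\Z)$. View a point of $S$ as a Euclidean norm on $\R^3$, and let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\Z^3$. Put $\theta_i=\log(\lambda_{i+1}/\lambda_i)$ and $\theta=\min(\theta_1,\theta_2)$. Where $\theta_i>0$, the vectors of length at most $\lambda_i$ span a locally constant rational subspace of dimension $i$. The function $\max(\theta_1,\theta_2)$ is proper on $\Gamma\backslash S$.
\item[(B)] $\Gamma$ is cocompact or has rational rank one. Let $\theta$ be the depth in an invariant family of disjoint cusp horoballs, and $0$ outside them. It is proper on $\Gamma\backslash S$.
\end{itemize}
All these functions are Lipschitz. In both cases there is a locally constant equivariant map from $\{\theta>0\}$ to a countable set of full flags in $\R^3$. We normalize the volume of $\Gamma\backslash S$ to be $1$, and fix an equivariant Borel map $\varpi:S\to\Gamma$ which sends bounded sets to finite sets. The letter $C$ denotes constants depending only on $\Gamma$, on their subscripts and, once it is fixed, on the exponent $p$.

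The stabilizer $P<G$ of the plane $\R^2\times0$ is isomorphic to the affine group of $\R^2$, and $S=P/O(2)$. So a point of $S$ is a pair $(v,Q)$, with $v\in\R^2$ and $Q$ a Euclidean norm on $\R^2$, and $o=(0,Q_0)$. The metric induced on $\R^2\times\{Q\}$ is a fixed multiple of $Q$. Let $P_0<P$ be the Borel subgroup of maps with upper triangular linear part. Let $N$ be its unipotent radical, and let $h_{s,t}$ be the linear map $\operatorname{diag}(2^{-s-t},2^{-s})$. For left Haar measure, right multiplication by $nh_{s,t}$, $n\in N$, has Jacobian $4^{s+t}$ on $P_0$. On $P$, right multiplication by $h$ has Jacobian $|\det h|^{-1}$, where $\det$ refers to the linear part.

\begin{definition}
A \textbf{model} is a Bernoulli shift $\Omega=\Omega_0^\Gamma$ with a measure preserving involution $\iota$ of $\Omega_0$, applied coordinatewise. A function is \textbf{even} if $f\circ\iota=f$, and \textbf{odd} if $f\circ\iota=-f$. A \textbf{field} is a $\Gamma$-equivariant random function, or differential form, on $S$.
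\end{definition}

We write $E$ for expectation over $\Omega$, and $\EE$ and $\|\cdot\|_p$ for the integral and norm over $\Gamma\backslash(\Omega\times S)$. We freely extend the base of a model, compatibly with $\iota$. All existence statements below are meant on such an extension.

After multiplying $\Omega_0$ by $[-1,1]$ with the sign change, $\iota$ is a free involution of an atomless space, and all of these are isomorphic. So we may assume that $\Omega$ consists of independent Brownian motions $(\beta^\gamma_u)_{0\le u\le1}$, $\gamma\in\Gamma$, with $\iota\beta=-\beta$. Let $(\mathcal F_u)$ be their filtration. A \textbf{net} is an even equivariant random subset of $S$ which is $1$-separated and $2$-dense. One can be built from fresh randomness by thinning a sequence of Poisson processes.

\begin{definition}
A \textbf{$k$-simplex} is a $(k+1)$-tuple in $S$ contained in a ball of radius $1$. A \textbf{cochain} with values in $\R$, $\Z$ or $\T$ is an equivariant random Borel function $x$ on simplices. We put
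$$|x|_\rho(a)=\sup\{|x(\sigma)|:\sigma\subset B(a,\rho)\},\qquad |x|=|x|_3,\qquad \|x\|_p=\|\,|x|\,\|_p,$$
using the distance to $0$ on $\T$. The \textbf{density} $\den(x)$ is the measure of $\{|x|\ne0\}$.
\end{definition}

Since $|x|_\rho(a)^p\le C\int_{B(a,\rho+1)}|x|^p$, replacing $|x|$ by $|x|_\rho$ increases norms by at most a factor $C_\rho$. The same holds for densities. An odd $\T$-valued cochain $y$ has an odd lift $\{y\}$ with values in $[-1/2,1/2]$; the value $1/2$ is lifted using an odd equivariant random sign. For integral $y$ we put $\{y\}=y$.

Balls in $S$ are convex. Coning off and subdividing barycentrically along geodesic simplices therefore gives the following property.

\begin{itemize}
\item[(F)] A reduced cycle made of $m$ simplices in $B(a,\rho)$ bounds a chain made of at most $C_\rho m$ simplices in $B(a,\rho)$. The filling is linear in the cycle, Borel, and equivariant under isometries.
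\end{itemize}
In particular, the chains form a free resolution of $\Z$ over $\Z\Gamma$.

To pass between real cochains and forms, take radial bump functions $\phi_a$ supported in $B(a,1/10)$ with $\int\phi_a\,da=1$, and put
$$Wx=\int x(a_0,\dots,a_k)\,\phi_{a_0}\,d\phi_{a_1}\wedge\dots\wedge d\phi_{a_k}\;da_0\cdots da_k .$$
Let $\mathcal S=f(\sqrt\Delta)$, where $\Delta$ is the Hodge Laplacian, $f$ is even, $f(0)=1$ and $\hat f\in C_c^\infty(-1,1)$. This operator commutes with $d$ and has a smooth kernel of range at most $1$. Let $I\omega(\sigma)$ be the integral of $\mathcal S\omega$ over the geodesic simplex $\sigma$. Both $W$ and $I$ commute with $d$ and are bounded for $\|\cdot\|_p$.

The operator $I\mathcal SW$ is dual to an augmentation preserving chain map, which sends a simplex to a bounded signed measure on nearby simplices. By (F) and induction on the degree,
\begin{equation}\label{deRham}
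1-I\mathcal SW=d\mathcal H+\mathcal Hd,\qquad |\mathcal Hx|\le C|x|_C ,
\end{equation}
for an equivariant linear operator $\mathcal H$.

\begin{lemma}\label{real}
For $1<p<2$ we have $H^2(\Gamma,L^p_0(\Omega))=0$, where $L^p_0$ denotes the real functions of mean zero.
\end{lemma}

\begin{proof}
We compute with a finite classifying space. By \cite[Theorem A]{BFGM}, a property (T) group has vanishing first cohomology in every isometric representation on an $L^p$-space, $1<p\le2$. Applied to an ultrapower of $L^p(\Omega)$, this shows that the $2$-coboundaries form a closed subspace.

The $\ell^2$-Betti numbers of $\Gamma$ vanish \cite{Bo,Ga}, and $L^2_0(\Omega)$ is a multiple of $\ell^2\Gamma$. So every $L^2_0$-valued $2$-cocycle lies in this closed subspace. The Ornstein--Uhlenbeck semigroup $O_t$ commutes with $\Gamma$, is analytic on $L^p$, and maps $L^p$ into $L^2$ for large $t$ \cite{St,Ja}. For an $L^p_0$-valued cocycle $x$, the class of $O_tx$ therefore vanishes for large $t$. It then vanishes for all $t>0$ by analyticity, and for $t=0$ by continuity.
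\end{proof}

We use stochastic calculus as in \cite{RY}. A field $f\in L^2$ has an It\^o representation $f=Ef+\sum_\gamma\int_0^1D^\gamma_uf\,d\beta^\gamma_u$. Write $D_u=D^e_u$ and $\dot f_u^2=\sum_\gamma|D^\gamma_uf|^2$. By equivariance, every field $Z\ge0$ satisfies
\begin{equation}\label{unfold}
E\int_S|D_uf|^2Z=\EE[\dot f_u^2Z].
\end{equation}
Hence $f\mapsto Df$ is an isometry from the $L^2$-fields with $Ef=0$ onto the square integrable predictable processes of $L^2$-forms on $S$. Any bounded operator $\sU$ on $L^2$-forms, equivariant or not, thus defines an operator $\widetilde\sU$ on these fields by $D_u\widetilde\sU f=\sU D_uf$. It preserves oddness, and $\widetilde{\mathcal S}=\mathcal S$.

\begin{lemma}\label{mart}
Let $1<p<2$, $p'=p/(p-1)$ and $\delta>0$. Let $f\in L^2$, $c\in L^{p'}$ and $Z\ge0$ be fields, and put $q_u=\delta+E[\,|f|\mid\mathcal F_u]$. The following hold, with constants depending on $p$.
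\begin{enumerate}
\item $\EE\int\dot f_u^2q_u^{p-2}du\le C\|q_1\|_p^p$ and $\EE\int\dot f_u^2q_u^{-1}du\le C\,\EE[q_1\log(q_1/\delta)]$.
\item $\EE\int\dot c_u^2Z^{2-p}du\le C\|c\|_{p'}^2\|Z\|_p^{2-p}$.
\item If $Ef=0$ and $\sU$ has a bounded kernel of finite range, then $\|\widetilde\sU f\|_p\le C_{\sU}\|f\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each component of $E[f\mid\mathcal F_u]$ is a difference of two martingales $m$ with $\delta\le m\le q$. It\^o's formula for $m^p$ and $m\log(m/\delta)$ gives (1). Part (2) follows from the H\"older and Burkholder--Davis--Gundy inequalities.

For (3), let $A$ be the average over balls whose radius is the range of $\sU$. By the Cauchy--Schwarz and Jensen inequalities,
$$\int_S|\sU w|^2(Aq_u)^{p-2}\le C_{\sU}\int_S|w|^2q_u^{p-2}$$
for every $L^2$-form $w$. Put $Z=\sup_uAq_u$, so that $\|Z\|_p\le C\|q_1\|_p$ by Doob's inequality. Apply Cauchy--Schwarz, \eqref{unfold}, (1) and (2) to $\EE\langle c,\widetilde\sU f\rangle=E\int\langle D_uc,\sU D_uf\rangle du$. This gives the bound $C_{\sU}\|c\|_{p'}\|q_1\|_p$. Now let $\delta\to0$.
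\end{proof}

The last lemma attaches an almost locally constant element of $\Gamma$ to the places where a field is unusually large.

\begin{lemma}\label{labels}
Given $C_0,\rho,\varepsilon>0$, there is $\Lambda$ with the following property. Let $F>0$ be an even integrable field such that $\log F$ is $C_0$-Lipschitz. Then there is an even equivariant random map $\ell:S\to\Gamma$ with
$$\EE\big[F;\ F\ge\Lambda\,EF\text{ and $\ell$ is not constant on }B(\cdot,\rho)\big]\le\varepsilon\,\EE F .$$
\end{lemma}

\begin{proof}
For $a\in S$ let $M^a_u=E[F(a)\mid\mathcal F_u]/EF(a)$, and write $dM^a=M^a\sum_\gamma\psi^a(\gamma)\,d\beta^\gamma$ with $\psi^a\in\ell^2(\Gamma,L^2[0,1])$. We work under the probability measure with density $M^a_1$. By Girsanov's theorem, $\log M_1^a$ equals $\frac12\|\psi^a\|^2$ plus the final value of a local martingale of quadratic variation $\|\psi^a\|^2$. So the event
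$$\{M_1^a\ge\Lambda,\ \|\psi^a\|^2\le\log\Lambda\}$$
has probability at most $4/\log\Lambda$. The same formula holds for $\log(M^a/M^{a'})$ and $\psi^a-\psi^{a'}$. This process is bounded by $2C_0\dist(a,a')$, so the mean of $\|\psi^a-\psi^{a'}\|^2$ is at most $4C_0\dist(a,a')$.

Let $\nu^a(\gamma)=\|\psi^a(\gamma)\|^2/\|\psi^a\|^2$; if $\psi^a=0$, take the point mass at $\varpi(a)$. These probability vectors are even, and $\|\nu^a-\nu^{a'}\|_1\le4\|\psi^a-\psi^{a'}\|/\|\psi^a\|$. Take fresh independent even exponential variables $e_\gamma$, and let $\ell_0(a)$ minimize $e_\gamma/\nu^a(\gamma)$. Given $\nu$, we have $\ell_0(a)\ne\ell_0(a')$ with probability at most $\|\nu^a-\nu^{a'}\|_1$.

Let $\ell(a)$ be the value of $\ell_0$ at the nearest point of a fresh net. If $\ell$ is not constant on $B(a,\rho)$, then $\ell_0(a')\ne\ell_0(a)$ for one of the boundedly many net points $a'\in B(a,\rho+2)$. The probability that this happens and $M_1^a\ge\Lambda$ is at most $C_{C_0,\rho}(\log\Lambda)^{-1/2}$. Multiply by $EF(a)$ and integrate over $a$.
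\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

\noindent\textbf{Step 1. Sparse almost cocycles are close to coboundaries.}

\begin{proposition}\label{fill}
There are $p\in(1,3/2]$ and $C,\delta_0>0$ such that the following holds. Let $y$ be an odd $2$-cochain with values in $\Z$ or $\T$, with $\|y\|_p<\infty$ and $\den(y)\le\delta_0$. Then there is an odd $1$-cochain $b$ with values in the same group such that $|b|\le C|y|_C$ and
$$\|y-db\|_p\le\tfrac12\|y\|_p+C\|dy\|_p .$$
\end{proposition}

\begin{proof}
All constants are uniform in $p\in(1,3/2]$ until we choose $p$ at the end. Assume $y\ne0$. Take $C_0$ larger than the volume growth exponent of $S$, and put
$$F(a)=\int_S|y|(a')^p\,e^{-C_0\dist(a,a')}\,da' .$$
Then $F$ satisfies the hypotheses of Lemma \ref{labels}. Moreover $\EE F\le C\|y\|_p^p$ and $|y|_\rho^p\le C_\rho F$.

\emph{A general construction.} Let $P_*$ be $P_0$ or $P$. Suppose we are given a countable $\Gamma$-set of labels and, for each label $\ell$, a left coset $\mathcal G_\ell$ of $P_*$ in $\operatorname{Isom}(S)$, with $\mathcal G_{\gamma\ell}=\gamma\mathcal G_\ell$. Suppose also that some of the points $a\in S$ carry a label $\ell(a)$, in an even equivariant way. Let $r$ be large.

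For $a=(v,Q)$ put $\lambda(a)=(v,2^rQ)$. For $a'=(v',Q')$, let $\lambda(a,a')$ be the path which goes straight from $(v,2^rQ)$ to $(v',2^rQ)$ and then geodesically to $(v',2^rQ')$. We cut it into edges of length at most $1$. These operations commute with $P$, so $\mathcal G_\ell$ transports them to operations $\lambda^\ell$.

Take a fresh net, and move each of its points independently to a uniform point of the unit ball around it. For $a\in S$, let $a^*$ be the new position of the net point nearest to $a$. Define a chain map $\Phi$ in degrees $0$ and $1$ as follows. On vertices with label $\ell$, and on edges with both vertices labelled $\ell$, put $\Phi a=\lambda^\ell(a^*)$ and $\Phi(a,a')=\lambda^\ell(a^*,a'^*)$. On entirely unlabelled vertices and edges, let $\Phi$ be the identity. On the remaining edges use subdivided geodesics.

By (F) there is a bounded equivariant $\Theta$ with $\partial\Theta a=\Phi a-a$ and $\partial\Theta e=e-\Phi e+\Theta\partial e$, which vanishes on entirely unlabelled vertices and edges. Put $b=y\circ\Theta$. This cochain is odd, and $|b|\le C_r|y|_\rho$ for some $\rho=\rho(r)$. Moreover, $(y-db)(\sigma)$ is the value of $y$ on the chain $\sigma-\Theta\partial\sigma$, whose boundary is $\Phi\partial\sigma$.

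For each triple $\alpha\in B(o,6)^3$ we shall choose a filling $\Sigma_\alpha$ of the loop $\lambda(\partial\alpha)$, with at most $C_r$ simplices. We enlarge $\rho$ so that these fillings lie well inside $B(o,\rho)$. Let $\mathcal O$ be the set of $a$ such that all points of $B(a,\rho)$ carry one and the same label. Give
$$\mathcal Y=\Gamma\backslash\Big(\Omega\times\bigsqcup_\ell\mathcal G_\ell\Big)$$
the measure coming from left Haar measure on $P_*$, normalized to project to the volume of $S$. For a field $f$ and $g\in\mathcal G_\ell$, put $\widehat f(g)=f(go)1_{\ell(go)=\ell}$. Then $\|\widehat f\|_{L^p(\mathcal Y)}$ is the norm of $f$ on the labelled points. We claim that
\begin{equation}\label{general}
\big\|\,|y-db|1_{\mathcal O}\big\|_p\le C\sup_\alpha\big\|\widehat{1_{\mathcal O}}(g)\,y(g\Sigma_\alpha)\big\|_{L^p(\mathcal Y)}+C_r\|dy\|_p ,
\end{equation}
where $C$ does not depend on $r$.

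Indeed, by (F), the values of $y$ on two bounded fillings of the same loop differ by at most $C_r|dy|_\rho$. So where $\widehat{1_{\mathcal O}}(g)=1$, and up to this error, $|y-db|(go)$ is the maximum of $|y(g\Sigma_\alpha)|$ over the boundedly many triples $\alpha=g^{-1}\sigma^*$ with $\sigma\subset B(go,3)$. Because of the random moves, the conditional laws of these triples are dominated by a fixed finite measure on $B(o,6)^3$. One can take a multiple of the sum of the volumes on the product and on its diagonals. This proves \eqref{general}.

Suppose that a simplex of $\Sigma_\alpha$ lies within distance $C$ of a point $ho$, where $h\in P_*$ has Jacobian $4^r$. Substituting $g\mapsto gh$ shows that it contributes at most
\begin{equation}\label{one}
C4^{-r/p}\|y\|_p
\end{equation}
to the right side of \eqref{general}. All the simplices used below are of this kind. In both applications, $\Sigma_\alpha$ begins with an annulus of $O(2^r)$ simplices. It joins the loop to the boundary of $\Delta_\alpha\times\{2^rQ_0\}$, where $\Delta_\alpha\subset\R^2$ is the triangle spanned by the first coordinates of $\alpha$.

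\emph{First application.} Fix a small $\kappa>0$, and take $P_*=P_0$. Where $\theta>\tau$, label a point by its flag, with the coset that carries the standard flag to it. Elsewhere use the labels $\gamma\in\Gamma$ of Lemma \ref{labels}, with $\mathcal G_\gamma=\gamma P_0$. Given $\varepsilon>0$, we can choose $\tau\in[1,C_{\rho,\varepsilon}]$ so that the $\rho$-neighbourhood of $\{\theta=\tau\}$ carries at most a fraction $\varepsilon$ of $\EE F$. Then the complement of $\mathcal O\cup\mathcal D$ carries at most a fraction $2\varepsilon$, where
$$\mathcal D=\{F<\Lambda\,EF,\ \theta\le\tau\}.$$

To complete $\Sigma_\alpha$, move $\partial\Delta_\alpha$ through the norms $h_{r-t,t}Q_0$, $0\le t\le r$. Its length stays $O(2^r)$. For the last norm the triangle fits in a rectangle of size $O(2^r)\times O(1)$, and we fill it there. This uses $O(r2^r)$ simplices, so by \eqref{one} the first term of \eqref{general} is at most $Cr2^{-r/3}\|y\|_p$. Choose $r$ large and then $\varepsilon$ small, in terms of $\kappa$. We obtain $y_1=y-db_1$ with
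\begin{equation}\label{first}
|y_1|^p\le C_\kappa F,\qquad \big\|\,|y_1|1_{\mathcal D^c}\big\|_p\le\kappa\|y\|_p+C_\kappa\|dy\|_p .
\end{equation}
On a compact set $\mathcal K\subset\Gamma\backslash S$ we have $EF\le C_{\mathcal K}\EE F$, because $\log EF$ is Lipschitz. As $\den(y_1)\le C_\kappa\delta_0$, it follows that
\begin{equation}\label{compact}
\big\|\,|y_1|1_{\mathcal D\cap\mathcal K}\big\|_p^p\le C_{\kappa,\mathcal K}\,\delta_0\|y\|_p^p .
\end{equation}
This finishes the proof in case (B).

\emph{Second application.} In case (A), apply the construction to $y_1$, with $P_*=P$ and a new $r$. Label a point by its rational line where $\theta_1>\tau'$, and by its rational plane where $\theta_1\le\tau'<\theta_2$. Let $\mathcal G_\ell$ consist of the isometries which carry the point at infinity fixed by $P$ to the one given by $\ell$. The unlabelled points form a compact set $\mathcal K$ modulo $\Gamma$.

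Let $g_1,\dots,g_k$ freely generate a discrete subgroup of $SL_2(\R)$, and take $r$ large compared with $k$. Cut $\Delta_\alpha\times\{2^rQ_0\}$ into squares of side $2^{r/2}$ and a boundary layer. Number the squares cyclically by $1,\dots,k$. Move the boundary of each square with number $i$ to the plane $\R^2\times\{2^rg_iQ_0\}$, through norms of constant determinant. Fill it there by translates of $h_{r,0}g_i\Box$, where $\Box$ is a fixed small square at $o$ made of two simplices. All boundary layers and moves together take $C_k2^{3r/2}$ simplices. The rest of $\Sigma_\alpha$ is
$$\pm\sum_{h\in V}h_{r,0}h\,\Box,\qquad V\subset P^1=\{h\in P:|\det h|=1\}.$$
Here the linear parts of the elements of $V$ are among the $g_i$, and each occurs at most $C4^r/k$ times.

For $g\in\mathcal G_\ell$, put $\phi(g)=\{y_1\}(g\Box)1_{\ell(go)=\ell}$. The last sum contributes at most $C4^{-r/p}\|\sum_{h\in V}\phi(\cdot\,h)\|_p$ to \eqref{general}. Write $\phi=\phi'+\phi''$, where $\phi''(g)=\phi(g)1_{\mathcal D}(go)$. We treat $\phi'$ by the triangle inequality and \eqref{first}. For $\phi''$ we claim that, if $\tau'\ge C_\kappa$, then
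\begin{equation}\label{cusp}
\Big\|\sum_{h\in V}\phi''(\cdot\,h)\Big\|_{L^p(\mathcal Y)}\le C_\kappa4^rk^{-1/2}\|y\|_p .
\end{equation}

Consider an orbit $\mathcal Z=\Gamma_\ell\backslash gP^1$, where $\Gamma_\ell$ is the stabilizer of $\ell$. It has finite volume. The function $\phi''$ is odd, so $E\phi''=0$. The representation of $P^1$ on such functions over $\mathcal Z$ is induced from $L^2_0(\Omega)$, so it is a multiple of the regular representation. The norm of $\sum_{h\in V}h$ in it is at most the norm of its image in the regular representation of $P^1/\R^2$. This is at most $C4^rk^{-1/2}$, since a sum of $k$ free generators has norm at most $2\sqrt k$. As $p\le2$,
\begin{equation}\label{orbit}
E\int_{\mathcal Z}\Big|\sum_{h\in V}\phi''(\cdot\,h)\Big|^p\le(C4^rk^{-1/2})^p\operatorname{vol}(\mathcal Z)\sup_{\mathcal Z}|\phi''|^p .
\end{equation}

Say $\ell$ is a line; planes are treated by duality. Up to a compact fibre, $\mathcal Z$ is a torus bundle over a fixed finite cover of the modular surface. The base records the shape of the lattice $\Z^3/(\Z^3\cap\ell)$. Where $\phi''\ne0$ we have $\theta_2\le\tau$, so this shape lies in a compact connected set depending only on $\kappa$. Let $\mathcal Z'$ be the part of $\mathcal Z$ over that set, and suppose that $\phi''$ does not vanish on $\mathcal Z$. Since $\tau'\ge C_\kappa$, the line $\ell$ is the unique shortest line throughout $\mathcal Z'$, and the tori there have bounded diameter. So $\mathcal Z'$ has diameter at most $C_\kappa$ and a fixed share of the volume.

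We have $|\phi''|^p\le C_\kappa EF$, and $\log EF$ is Lipschitz. Hence
$$\operatorname{vol}(\mathcal Z)\sup_{\mathcal Z}|\phi''|^p\le C_\kappa\int_{\mathcal Z'}EF .$$
These sets $\mathcal Z'$ cover each point of $\Gamma\backslash S$ at most once for lines and once for planes. Integrating \eqref{orbit} over all orbits proves \eqref{cusp}.

Finally, choose $\tau'$ in a sufficiently long interval $[C_\kappa,C_{\kappa,r}]$ so that the $\rho$-neighbourhood of $\{\theta_1=\tau'\}\cup\{\theta_2=\tau'\}$ contributes at most $\kappa\|y\|_p$ to $\|y_1-db_2\|_p$. This is possible because $|y_1-db_2|^p\le C_{\kappa,r}F$. Any other point either lies in $\mathcal O$, or lies in $\mathcal K$ and satisfies $|y_1-db_2|=|y_1|$. Combining \eqref{general}--\eqref{cusp} gives
\begin{align*}
\|y_1-db_2\|_p\le{}&C4^{r(1-1/p)}\big(\kappa+C_\kappa k^{-1/2}+C_{\kappa,k}2^{-r/2}\big)\|y\|_p\\
&+\big(2\kappa+C_{\kappa,r}\delta_0^{1/p}\big)\|y\|_p+C_{\kappa,r}\|dy\|_p .
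\end{align*}
Choose $\kappa$, then $k$, then $r$. Next choose $p$ with $4^{r(1-1/p)}\le2$, and last choose $\delta_0$. Then $b=b_1+b_2$ works.
\end{proof}

From now on $p$ is fixed and $\|\cdot\|=\|\cdot\|_p$.

\begin{corollary}\label{iterate}
\begin{enumerate}
\item Let $k\ge1$, and let $y$ be an odd $\T$-valued $2$-cochain whose density is small enough in terms of $k$. There is an odd $b$ with $\|b\|\le C_k\|y\|$ and $\|y-db\|\le2^{-k}\|y\|+C\|dy\|$.
\item Let $\eta>0$, and let $m$ be an odd integral $2$-cochain with $\|m\|^p\le\delta_0$ and $\|dm\|\le\eta$. There is an odd integral $b$ of finite norm with $\|m-db\|\le C\eta$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply the proposition $k$ times. For (2), note that $\den(m)\le\|m\|^p$. As long as $\|m\|>4C\eta$, the proposition reduces the norm by a factor $3/4$.
\end{proof}

\noindent\textbf{Step 2. A small primitive can be replaced by a sparse one.}

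\begin{proposition}\label{sparse}
For each $\kappa>0$ there are $\eta,\delta_1,M>0$ such that the following holds. Let $0<\delta\le\delta_1$, and let $x$ be an odd real $2$-cochain of finite norm with
$$\|dx\|_1\le\delta,\qquad\|dx\|^p\le\delta,\qquad\|Wx\|^2\log(1/\delta)\le\eta .$$
Then there is an odd real $2$-cochain $y$ with
$$\|y\|^p\le M\delta,\qquad\den(y)\le M\delta,\qquad\|dx-dy\|\le\kappa\delta^{1/p}.$$
\end{proposition}

We need two lemmas. Identify $S$ with the group of elements $nh_{s,t}$, $n\in N$. For a large compact set $N_0\subset N$, put
$$k_{r,R}(nh_{s,t})=2^{-s-t}(2^{-s}+2^{-t})$$
if $n\in N_0$, $\min(s,t)\ge-C$ and $r-C\le\max(s,t)\le R$. Put $k_{r,R}=0$ otherwise.

\begin{lemma}\label{kernel}
For every large $r$ there are operators $\sT,\sU$ on $3$-forms, with bounded kernels of finite range, such that $\mathcal S=d\sT+\sU$. For every $R\ge4r$ one can write $\sU d=\sU'd+\sU''$, where the kernels of $\sU'$ and $R\sU''$ at $(a,a')$ are bounded by $Ck_{r,R}(a^{-1}a')$.
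\end{lemma}

\begin{proof}
Let $\partial_1,\partial_2,\partial_3=[\partial_1,\partial_2]$ be the left invariant root vector fields on $N$. The dual forms $\alpha_1,\alpha_2,\alpha_3$ have lengths comparable to $2^{-s},2^{-t},2^{-s-t}$ on $S$, and $d\alpha_3=-\alpha_1\wedge\alpha_2$. For $\mu\in\{1,ds,dt,ds\wedge dt\}$, define
$$\pi(f\alpha_2\wedge\mu)=\big(f\alpha_2+(\partial_1f)\alpha_3\big)\wedge\mu ,$$
and let $\pi$ kill all other monomials. Then $d\pi(f\alpha_2)$ has no $\alpha_1\wedge\alpha_2$ component.

On forms supported in a quadrant $s,t\ge-C$, let $K_1$ be contraction with $\partial_s$ followed by integration from $-\infty$ to $s$. Define $K_2$ in the same way with $t$. Then $dK_i+K_id=1$. Hence
$$K=K_1+[d,\pi K_1K_2]=(1-\pi)K_1+\pi K_2+[d,\pi]K_1K_2$$
satisfies $dK+Kd=1$. It commutes with left translations.

Apply $K$ to a smooth compactly supported $3$-form. All three terms have bounded coefficients and are supported over a compact subset of $N$. The first is supported where $|t|\le C$, and each of its monomials contains $\alpha_1$ or $\alpha_3$. The second is supported where $|s|\le C$, and each of its monomials contains $\alpha_2$ or $\alpha_3$. The third involves only $\alpha_1\wedge\alpha_3$ and $\alpha_2\wedge\alpha_3$. So the result has length at most $C2^{-s-t}(2^{-s}+2^{-t})$.

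Define $K^r$ by the last expression for $K$, with the integrals taken only over $[s-r,s]$ and $[t-r,t]$. It obeys the same bound, preserves compactness of supports, and agrees with $K$ where $\max(s,t)\le r-C$.

For a $3$-form $w$, let $\sT w$ be the image under $\mathcal S$ of the current $\gamma\mapsto\pm\int K^r\gamma\wedge w$, and put $\sU=\mathcal S-d\sT$. The components of $\mathcal Sw$ at $o$ are the integrals $\int\psi\wedge w$, for finitely many test $2$-forms $\psi$. With the right choice of sign, those of $\sU w$ are $\int\omega_r\wedge w$, where $\omega_r=\psi-K^rd\psi$.

The form $\omega=\psi-Kd\psi$ is closed. Let $\chi(s,t)$ equal $1$ where $\max(s,t)\le R/2$ and $0$ where $\max(s,t)\ge R$, with $|d\chi|\le C/R$. For a $2$-form $w$,
$$\int\omega_r\wedge dw=\int(\omega_r-\chi\omega)\wedge dw-\int d\chi\wedge\omega\wedge w .$$
These two terms and their left translates define $\sU'$ and $\sU''$.
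\end{proof}

For fields $c,f\in L^2$, put
$$\mathcal B(c,f)=E\int_0^1\!\!\int_S\!\int_S|D_uc(a)|\,k_{r,R}(a^{-1}a')\,|D_uf(a')|\,da'\,da\,du .$$
The obvious bound for this form grows linearly in $R$. For sparse fields much more is true.

\begin{lemma}\label{bilinear}
There is $\epsilon>0$ with the following property. Let $\delta$ be small, let $L=\log(1/\delta)$, and suppose that $RL\delta\le1$, $\|c\|_{p'}^{p'}\le\delta$ and $\|c\|_1\le M\delta$. Suppose that either
\begin{enumerate}
\item $\|f\|_1\le\delta$, $\|f\|^p\le\delta$ and $\lambda=L$, or
\item $\|f\|\le\delta$ and $\lambda=1$.
\end{enumerate}
Then
$$\mathcal B(c,f)\le C2^{-\epsilon r}\delta^{1/p'}(\delta+\|f\|)+C_M(R\lambda\delta)^{1/2}\delta .$$
\end{lemma}

\begin{proof}
We may decrease $\epsilon$ from line to line. The diagram automorphism exchanges $s$ and $t$, so it suffices to treat the part $s\ge t$ of the kernel.

\emph{Dyadic decomposition.} The norms on $\R^2$ of determinant one form a hyperbolic plane. Take disjoint balls $O$ of a fixed large radius in it. For each $O$, take a dyadic grid in $\R^2$ whose $m$th generation consists of squares of side $C2^{-m}$ for the norm at the centre of $O$. Call the sets
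$$(\text{square of generation }m)\times[2^m,2^{m+1})O,\qquad m\in\Z,$$
the cells of a forest. They are disjoint and have bounded diameter. Right multiplication by $h_{1,0}$ doubles the norm, so it maps each cell onto a union of four cells.

By colouring a net in the hyperbolic plane and shifting the grids by thirds, we get finitely many forests with the following property. Each ball $B(a,C)$ lies in $\bigcup_{|l|\le C'}\cell(a)h_{l,0}$ for one of the forests. Put $\Sh_{ij}(a)=\cell(a)h_{i,j}$, taken to be empty if $a$ lies in no cell, and
$$\mathcal B_{ij}(c,f)=E\int_0^1\!\!\int_S|D_uc(a)|\;2^{-i-j}\!\int_{\Sh_{ij}(a)}|D_uf|\;da\,du .$$
Our part of $\mathcal B$ is at most the sum, over the forests, of $C\sum_{j\ge-C}2^{-j}\sum_{r-C\le i\le2R}\mathcal B_{ij}$. Fix a forest and $j$.

The set $\Sh_{ij}(a)$ lies in a rotation invariant shell around $a$, of volume at most $C4^{i+j}$ and at distance at least $i/C-C$ from $a$. Let $A_{ij}$ be the average over this shell. The group $G$ acts ergodically on $\Gamma\backslash(\Omega\times G)$. In unitary representations of $G$ without invariant vectors, the coefficients of $SO(3)$-fixed unit vectors decay uniformly and exponentially \cite{Oh}. Interpolating with $L^1$, we get
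\begin{equation}\label{decay}
\|A_{ij}Z-\EE Z\|\le C2^{-\epsilon i}\|Z\|
\end{equation}
for every scalar field $Z$.

Let $q_u=\delta+E[\,|f|\mid\mathcal F_u]$, so that $\EE q_u\le2\delta$. Call $(a,i)$ \emph{heavy} at time $u$ if $A_{ij}q_u(a)>4\delta$, and \emph{light} otherwise. Split $\mathcal B_{ij}$ accordingly.

\emph{Heavy terms.} Let $Z_i=\sup_u|A_{ij}q_u-\EE q_u|$. By Doob's inequality and \eqref{decay}, $\|Z_i\|\le C2^{-\epsilon i}\|q_1\|$. If $(a,i)$ is heavy, then $A_{ij}q_u(a)\le2Z_i(a)$. So the Cauchy--Schwarz and Jensen inequalities give
$$\Big(2^{-i-j}\int_{\Sh_{ij}(a)}|D_uf|\Big)^2\le CZ_i(a)^{2-p}\int_{\Sh_{ij}(a)}|D_uf|^2q_u^{p-2}.$$
The points $a$ for which $\Sh_{ij}(a)$ contains a given point fill at most one cell. By Cauchy--Schwarz, \eqref{unfold} and Lemma \ref{mart},
\begin{equation}\label{heavy}
\mathcal B_{ij}^{\rm heavy}\le C\|c\|_{p'}\|Z_i\|^{1-p/2}\|q_1\|^{p/2}\le C2^{-\epsilon i}\delta^{1/p'}(\delta+\|f\|).
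\end{equation}

\emph{Light terms.} Put
$$\Psi_u=\int_S|D_uc(a)|\sum_{\substack{0\le i\le2R\\(a,i)\text{ light}}}2^{-i-j}1_{\Sh_{ij}(a)}\,da ,$$
and expand $\int_S\Psi_u^2q_u$. Suppose that $\Sh_{ij}(a)$ meets $\Sh_{i'j}(a')$, with $l=i-i'\ge0$. Then $a'\in\Sh_{l0}(a)$. Since $(a',i')$ is light, the integral of $q_u$ over the intersection is at most $C\delta4^{i'+j}$. Summing over $i'$ gives
$$E\int_0^1\!\!\int_S\Psi_u^2q_u\le CR\delta\,\mathcal B_*,\qquad\text{where }\ \mathcal B_*=\sum_{0\le l\le2R}\mathcal B_{l0}(c,c)<\infty .$$
In both cases of the lemma, $\EE[q_1\log(q_1/\delta)]\le C\lambda\delta$. By Cauchy--Schwarz and Lemma \ref{mart}(1),
\begin{equation}\label{light}
\sum_{0\le i\le2R}\mathcal B_{ij}^{\rm light}=E\int_0^1\!\!\int_S\Psi_u|D_uf|\le C(R\delta\,\mathcal B_*)^{1/2}(\lambda\delta)^{1/2}.
\end{equation}

It remains to bound $\mathcal B_*$. The field $f=c$ satisfies hypothesis (1) with $(M+1)\delta$ in place of $\delta$. Applying \eqref{heavy} and \eqref{light} to it, with $j=0$, we get
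$$\mathcal B_*\le C_M\delta+C_M(RL\delta)^{1/2}(\delta\,\mathcal B_*)^{1/2}.$$
Hence $\mathcal B_*\le C_M\delta$. The lemma now follows from \eqref{heavy} and \eqref{light}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
It suffices to obtain the error $C\kappa\delta^{1/p}$. The truncations of $x$ converge to $x$ in norm, so we may assume that $x$ is bounded. Put $\xi=Wx$ and $\zeta=d\xi=Wdx$. Choose $r$ large with $2^{-\epsilon r}\le\kappa$. By \eqref{deRham} and Lemma \ref{kernel},
$$dx=dy_0+I\widetilde\sU\zeta,\qquad y_0=\mathcal Hdx+I\widetilde\sT\zeta,\qquad\widetilde\sU\zeta=\widetilde{\sU'}\zeta+\widetilde{\sU''}\xi .$$

Fix $p_0\in(1,p)$. We have $\|dx\|_{p_0}^{p_0}\le2\delta$. By Lemma \ref{mart}(3), both $y_0$ and $\widetilde\sU\zeta$ have $p_0$th and $p$th moments at most $C_r\delta$. So there is a threshold, depending only on $\kappa$, such that their values below it contribute at most $\kappa\delta^{1/p}$ to their norms. The values above it occur on a set of measure at most $M\delta$, with $M=M(\kappa)\ge C_r$. Let $y$ be $y_0$ with the small values replaced by zero.

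By duality, it remains to show that $|\EE\langle c,\widetilde\sU\zeta\rangle|\le C\kappa\delta$ when $c$ is supported on that set and $\|c\|_{p'}^{p'}\le\delta$. Such a field satisfies $\|c\|_1\le M\delta$. Take $R=\vartheta/(L\delta)$ with $\vartheta\le1$. Apply Lemma \ref{bilinear} to $\zeta/C$ and to $\delta\xi/\|\xi\|$. This gives
\begin{align*}
|\EE\langle c,\widetilde\sU\zeta\rangle|&\le C\mathcal B(c,\zeta)+CR^{-1}\mathcal B(c,\xi)\\
&\le\Big(C\kappa+C_M\sqrt\vartheta+C\|\xi\|L\delta^{1/p'}/\vartheta+C_M\|\xi\|\sqrt{L/\vartheta}\Big)\delta .
\end{align*}
Since $\|\xi\|^2L\le\eta$, it suffices to choose $\vartheta$, then $\eta$, and then $\delta_1$ small.
\end{proof}

\noindent\textbf{Step 3. Untwisting the cocycle.}

\begin{proof}[Proof of Theorem \ref{main}]
Take a class in $H^2(\Gamma\act X;\T)$. Pulling a homogeneous representative back by $\varpi$, we get a $\T$-valued $2$-cochain $c(Y)$, $Y\in X$, with $dc=0$. Let $\mu_\varepsilon$ be the law on $X_0^2$ of a pair whose second entry is obtained from the first by resampling with probability $\varepsilon$.

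Consider a model with a map $Y:\Omega_0\to X_0$ such that $(Y,Y')=(Y,Y\circ\iota)$ has law $\mu_\varepsilon$. An \emph{$\varepsilon$-lift} is an odd real cochain on such a model which equals $c(Y)-c(Y')$ modulo $1$. Lifting $c$ to $[0,1)$ gives an $\varepsilon$-lift $x^0_\varepsilon$. By dominated convergence, $\|x_\varepsilon^0\|\to0$ as $\varepsilon\to0$. Fix $\rho_0>0$ with $(6\rho_0)^p\le\delta_0$, and put
$$D(\varepsilon)=\inf\{\|dx\|:x\text{ is an $\varepsilon$-lift and }\|x\|\le3\rho_0\}.$$
Then $D(\varepsilon)\to0$ as $\varepsilon\to0$.

Two $\varepsilon$-lifts can be placed on the fibre product of their models over $(Y,Y')$, and there their difference is integral. Corollary \ref{iterate}(2) therefore gives the following.

\begin{itemize}
\item[($*$)] If $x,x'$ are $\varepsilon$-lifts of norm at most $3\rho_0$ and $\|dx\|+\|dx'\|<\eta$, then there is an $\varepsilon$-lift $x''$ with $dx''=dx'$ and $\|x''-x\|\le C\eta$.
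\end{itemize}
Taking $x=x^0_\varepsilon$, we see that for small $\varepsilon$ the infimum is unchanged if we require $\|x\|\le\rho_0$.

Now glue two copies of a model along $Y'$. If $x$ is an $\varepsilon$-lift, then $x(\omega_1)-x(\omega_2)$ is odd for the exchange of the copies. It is an $\varepsilon'$-lift, where $1-\varepsilon'=(1-\varepsilon)^2$. So for small $\varepsilon$,
\begin{equation}\label{double}
D\big(1-(1-\varepsilon)^2\big)\le2D(\varepsilon).
\end{equation}

\emph{We claim that $D(\varepsilon)=0$ for arbitrarily small $\varepsilon>0$.} Suppose not, and fix a small $\kappa>0$. By \eqref{double}, the sequence $1-\exp(-2^{-k})$ has a subsequence $\varepsilon_1>\varepsilon_2>\cdots$ such that the numbers $D_n=D(\varepsilon_n)>0$ satisfy
\begin{equation}\label{scales}
\kappa D_n/2\le D_{n+1}\le\kappa D_n .
\end{equation}
Choose $\varepsilon_n$-lifts $x_n$ with $\|x_n\|\le\rho_0$ and $\|dx_n\|\le2D_n$. If $(Y_1,Y_2)$ is any pair with law $\mu_{\varepsilon_n}$ on the base of a Bernoulli shift, we attach a conditionally independent copy of the model of $x_n$ to it. We denote the resulting cochain by $x_n(Y_1,Y_2)$.

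Write $x\equiv_nx'$ if $x-x'=db+e$ for real cochains with $\|b\|<\infty$ and $\|e\|\le CD_n$. This relation survives conditional expectation onto invariant $\sigma$-algebras. Suppose that each pair among $Y_1,Y_2,Y_3$ has law $\mu_{\varepsilon_n}$ or $\mu_{\varepsilon_{n+1}}$. Then, with the corresponding lifts,
\begin{equation}\label{triangle}
m:=x(Y_1,Y_2)+x(Y_2,Y_3)-x(Y_1,Y_3)\equiv_n0 .
\end{equation}
Indeed, $m$ is integral and $Em=0$. Apply Corollary \ref{iterate}(2) to the difference $m(\omega)-m(\omega')$ of two independent copies, and take the conditional expectation given $\omega$.

Let $\Xi=(\Xi_\gamma)$ be independent uniform variables in $[0,1]$, independent of $Y$. Let $Y^{(n)}$ be obtained from $Y$ by resampling the sites with $\Xi_\gamma\le\varepsilon_n$, using fresh randomness for each $n$. Put
$$u_n(Y)=E[x_n(Y,Y^{(n)})\mid Y,\Xi],$$
suppressing the dependence on $\Xi$. Let $E_n$ be the conditional expectation given $\Xi$ and the $Y_\gamma$ with $\Xi_\gamma>\varepsilon_n$. These $\sigma$-algebras increase with $n$, and $E_nu_n=0$ by oddness.

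Apply \eqref{triangle} to $(Y,Y^{(n+1)},Y^{(n)})$, and condition on $(Y,\Xi)$. Apply it also to $(Y,Y',Y'')$, where $Y'$ and $Y''$ are conditionally independent versions of $Y^{(n)}$, and condition on $\Xi$ and the model of $x_n(Y,Y')$. We obtain
\begin{equation}\label{relations}
u_n-u_{n+1}\equiv_nE_{n+1}u_n,\qquad x_n(Y,Y')\equiv_nu_n(Y)-u_n(Y').
\end{equation}

Write the first relation as $u_n-u_{n+1}=E_{n+1}u_n+db_n+e_n$. For any $n_1$, the cochain
$$w=u_1-u_{n_1+1}-\sum_{n\le n_1}e_n=\sum_{n\le n_1}(E_{n+1}u_n+db_n)$$
has norm bounded independently of $n_1$. The terms $E_{n+1}u_n$ are martingale differences. So $w_n=(E_{n+1}-E_n)w$ satisfies $w_n\equiv_nu_n-u_{n+1}$ for $n\le n_1$. Since $p\le2$, the inequalities of Burkholder and Minkowski give
$$\sum_{n\le n_1}\|Ww_n\|^2\le C\|w\|^2 .$$
The harmonic series diverges. Taking $n_1$ large, we thus find arbitrarily large $n$ for which $n\|Ww_n\|^2$ is as small as we wish.

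Fix such an $n$, and work on the model of $x_n=x_n(Y,Y')$ extended by the even variable $\Xi$. By \eqref{relations},
$$x_n-u_{n+1}(Y)+u_{n+1}(Y')\equiv_nw_n(Y)-w_n(Y').$$
Taking odd parts, we get an odd cochain $x$ with
$$dx=dx_n-du_{n+1}(Y)+du_{n+1}(Y'),\qquad\|Wx\|\le2\|Ww_n\|+CD_n .$$
Put $\delta=(6D_n)^p$, so that $\|dx\|^p\le\delta$. The cochains $dx_j$ are integral, so $\|du_j\|_1\le\|dx_j\|_1\le\|dx_j\|^p$. Hence also $\|dx\|_1\le\delta$. By \eqref{scales}, $\log(1/\delta)=O(n)$. So Proposition \ref{sparse} applies for a suitable $n$. It gives an odd $y$ with
$$\|y\|^p\le M\delta,\qquad\den(y)\le M\delta,\qquad\|dx_n-dy\|\le10\kappa D_n .$$

Let $\bar y$ be $y$ modulo $1$. Since $dx_n$ is integral, $\|d\bar y\|\le10\kappa D_n$. Choose $k$ with $6M^{1/p}2^{-k}\le\kappa$. For large $n$, Corollary \ref{iterate}(1) gives an odd $b$ with $\|b\|\le C_\kappa D_n$ and $\|\bar y-db\|\le C\kappa D_n$. The cochain
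$$m=y-d\{b\}-\{\bar y-db\}$$
is odd and integral, and $\|m\|\le C_\kappa D_n\le\rho_0$. So $x_n-m$ is an $\varepsilon_n$-lift of norm at most $2\rho_0$, and
$$D_n\le\|d(x_n-m)\|=\|dx_n-dy+d\{\bar y-db\}\|\le C\kappa D_n .$$
The last constant does not depend on $\kappa$. For small $\kappa$ this is a contradiction, which proves the claim.

Fix a small $\varepsilon>0$ with $D(\varepsilon)=0$. By ($*$), there are $\varepsilon$-lifts $x_j$ on successive extensions, for all large $j$, with $\|dx_j\|\le2^{-j}$ and $\|x_{j+1}-x_j\|\le C2^{-j}$. On the inverse limit $\Omega$ they converge to a lift $x$ with $dx=0$. This is a cocycle of $\Gamma$ with values in $L^p_0(\Omega)$, so it is a coboundary by Lemma \ref{real}. Hence $c(Y)$ and $c(Y')$ are cohomologous on $\Omega$. By Lemma \ref{descent}, they are cohomologous on $(X_0^2,\mu_\varepsilon)^\Gamma$.

Finally, cover $[0,1]$ by finitely many subintervals of length $\varepsilon$. For each of them in turn, resample the sites whose $\Xi_\gamma$ lies in it. No step changes the class of $c$, and the last configuration is independent of the first. By the injectivity in Lemma \ref{descent}, the two pull-backs of our class to $X\times X$ agree. The same lemma, applied over a point, shows that the class comes from a unique element of $H^2(\Gamma,\T)$.

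For $SL_3(\Z)$, the integral cohomology is finite in positive degrees and $H^3(SL_3(\Z),\Z)\cong(\Z/2\Z)^2$ \cite{So}. Hence $H^2(SL_3(\Z),\T)\cong(\Z/2\Z)^2$.
\end{proof}

\section{Applications}\label{sec4}

In this section the base is not a single point, so the Bernoulli shift is essentially free. We first show that for $SL_3(\Z)$ the theorem does not extend to degree three.

\begin{corollary}\label{degrees}
Let $\Gamma=SL_3(\Z)$. Then $H^n(\Gamma\act X;\T)$ is zero for $n=1$, is $(\Z/2\Z)^2$ for $n=2$, is divisible for $n=3$, and is zero for $n\ge4$. In particular, it is not isomorphic to $H^n(\Gamma,\T)$ for $n=3$.
\end{corollary}

\begin{proof}
The group $\Gamma$ is perfect, so the first two assertions follow from \cite{PS} and Theorem \ref{main}. By \cite{So}, $\Gamma$ acts with finite stabilizers on a contractible $3$-dimensional complex. By freeness, $L^0(X,\T)$ and $L^0(X,\Z)$ are coinduced modules for each finite subgroup. So the cohomology of $\Gamma$ with these coefficients vanishes above degree three. It follows that $H^3(\Gamma\act X;\T)$ is a quotient of the vector space $H^3(\Gamma,L^0(X,\R))$. On the other hand, $H^3(\Gamma,\T)\cong H^4(\Gamma,\Z)$ is finite and non-zero \cite{So}.
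\end{proof}

\begin{corollary}
Let $\Gamma$ be a lattice in $SL_3(\R)$. Let $A\subset M$ be a Cartan inclusion whose equivalence relation is the orbit relation of a Bernoulli shift $\Gamma\act X$. Then $A\subset M$ is isomorphic to $L^\infty(X)\subset L^\infty(X)\rtimes_\omega\Gamma$ for a scalar cocycle $\omega\in Z^2(\Gamma,\T)$. For $\Gamma=SL_3(\Z)$ and a given base there are at most four such inclusions, and each is isomorphic to its opposite.
\end{corollary}

\begin{proof}
By \cite{FM}, the inclusion is determined by the relation and a class in its second cohomology group. The opposite inclusion corresponds to the negative of that class. Now apply Theorem \ref{main}.
\end{proof}

\section{Further Questions}\label{sec5}

The proof leaves several questions open.

(1) The tempered cohomology of $SL_m(\R)$ begins in degree $\lfloor m^2/4\rfloor$. Is \eqref{nat} an isomorphism for the Bernoulli shifts of $SL_m(\Z)$, $m\ge4$, in all degrees up to and including this one?

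(2) Proposition \ref{sparse} uses the Bernoulli structure through its continuous filtration. Does it hold for every action whose Koopman representation on functions of mean zero is tempered?

(3) Which mixing algebraic actions of $SL_3(\Z)$ have second cohomology group $(\Z/2\Z)^2$? By Theorem \ref{main}, a free action with any other second cohomology group is not orbit equivalent to a Bernoulli shift of $SL_3(\Z)$.

\end{document}
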